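\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{convention}[equation]{Convention}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\PP}{\mathsf P}
\newcommand{\ee}{\mathsf e}
\newcommand{\sss}{\mathsf s}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Almost exponentially many minimal doublings of the equatorial two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large $\gamma$ the round three-sphere contains at least $\exp(\gamma/C^{\log^*\gamma})$ pairwise noncongruent closed embedded minimal surfaces of genus $\gamma$ and area less than $8\pi$. Here $\log^*$ is the iterated logarithm. Each surface doubles the equatorial two-sphere, has equidistributed catenoidal bridges of asymptotically equal size, and has no symmetry other than the reflection exchanging its sheets. The previous lower bounds were quadratic in $\gamma$, and linear for area below $8\pi$.
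\end{abstract}
\maketitle

\section{Introduction}

\subsection*{The general framework}

A doubling of the equator $\Sigma\subset\mathbb S^3$ is a minimal surface that resembles two copies of $\Sigma$ connected through small catenoidal bridges. Kapouleas \cite{K} reduced the construction of doublings to the study of singular solutions of the Jacobi equation, called linearized doubling (LD) solutions. Kapouleas and McGrath \cite{KM2} then obtained doublings with $m$ bridges on each of $2k$ parallel circles, for $m$ large in terms of $k$, and variants with bridges at the poles or on the equator. They generalized the method in \cite{KM3}. Chu and Stern \cite{CS} recognized the matching conditions as the critical point equation of a Coulomb-type energy, and built doublings in generic metrics from nondegenerate critical points.

Yau \cite[Problem 96]{Y} asked for the structure of the space $\mathcal M_\gamma$ of congruence classes of embedded minimal surfaces of genus $\gamma$ in $\mathbb S^3$. Ketover \cite{Ket} proved $|\mathcal M_\gamma|\ge c\gamma/\log\log\gamma$. Karpukhin, Kusner, McGrath and Stern \cite{KKMS} found $\lfloor(\gamma-1)/4\rfloor+1$ doublings of $\Sigma$ with area below $8\pi$, and the areas of these are estimated in \cite{KMS}. To my knowledge the best bound valid for all large genera is $|\mathcal M_\gamma|\ge c\gamma^2$, proved in \cite{KM4} by doubling the Clifford torus. All these counts enumerate symmetry patterns.

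\subsection*{Brief discussion of the results}

Let $\log^*\gamma$ be the number of times $\log$ must be applied to $\gamma$ to reach a value at most $1$.

\begin{thmA}
There is a constant $C$ such that for every large $\gamma$ there are at least
\[
\exp\big(\gamma\,C^{-\log^*\gamma}\big)
\]
pairwise noncongruent closed embedded minimal surfaces of genus $\gamma$ in $\mathbb S^3$. Each of them, $M$, has the following properties.
\begin{enumerate}
\item[(i)] $M$ is a doubling of $\Sigma$ with $\gamma+1$ bridges, which equidistribute in $\Sigma$ as $\gamma\to\infty$.
\item[(ii)] The sizes of the bridges satisfy $\tau_{\max}/\tau_{\min}\le1+C\gamma^{-1/4}$.
\item[(iii)] $8\pi-\operatorname{Area}(M)=\exp\big(-\gamma/2+O(\log^C\gamma)\big)$.
\item[(iv)] The only nontrivial isometry of $\mathbb S^3$ preserving $M$ is the reflection in $\Sigma$.
\end{enumerate}
\end{thmA}

The count eventually exceeds $\exp(\gamma/\log\log\log\gamma)$, and likewise for any fixed number of logarithms. Compared with \cite{KM2}, every large genus occurs, the dihedral symmetry is gone, and the uniformity of sizes needs no iterated limit.

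The natural target is $e^{c\gamma}$, and Theorem A falls short of it. The construction nests about $\log^*\gamma$ levels and loses a constant factor in the exponent at each one. I could not remove this loss. No upper bound is claimed.

\subsection*{Outline of the approach}

The bridges behave like logarithmic charges in a uniform neutralizing background. We do not determine the position of most of them. We let them maximize the area, so that they form a conducting gas. In this gas we immerse \emph{cages}. A cage consists of two concentric dense rings of bridges, which are a saddle point of the energy and enclose a small droplet of gas. The droplet may contain much smaller cages. Cages move freely but cannot cross one another, so the nesting tree survives the maximization. Theorem A counts these trees.

Three facts make this work.
\begin{itemize}
\item After the ring positions are eliminated, a cage acts as a dielectric of positive permittivity (Lemma \ref{Lplanar}). This keeps the problem for the potential convex.
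\item A cage that is disturbed in any way can be moved elsewhere at a profit (Lemma \ref{Lmove}). Hence no constraint is active at a maximum.
\item The gluing is variational (Proposition \ref{Pglue}), so the maximum need not be nondegenerate.
\end{itemize}

Several ingredients are borrowed. Our functional is a dual form of the energy in \cite{CS}. The initial surfaces and the linear theory follow \cite{K}, and the area expansion is that of \cite{KM3}. The spectrum of a single ring is classical \cite{H}. Lemma \ref{Lobs} adapts the nondegeneracy estimate for the obstacle problem \cite{C}. The separation of points uses an argument of Lieb (see \cite{RS}). For a related count, Cl\'ement and Steinerberger \cite{ClS} found $\exp(c\sqrt n)$ critical points of steep Riesz energies of $n$ points on a torus.

\subsection*{Organization of the presentation}

Section 2 introduces the functional, Section 3 analyzes one cage, and Section 4 defines the configurations. Section 5 studies the maximizers and produces matched LD solutions. Section 6 contains the gluing and the proof of Theorem A.

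\section{Elementary geometry and notation}

\begin{convention}
Let $g$ be the round metric of $\Sigma$, and put $N=\gamma+1$ and $\sigma_0=N/4$. We fix constants $B,\delta,\epsilon,\ell,\theta,a$ in this order. The integers $B$ and $a$ are large and the others are small. Then we take $N$ large. In the proofs, $C$ and $c$ may depend on $B,\delta,\epsilon,\ell$, but not on $\theta,a,N$. We write $o(1)$ for a quantity that becomes uniformly small when $a$, and then $N$, is large. We write $\PP$ for any quantity bounded by $\log^CN$.
\end{convention}

\subsection*{The scaled metric and mollifiers}

Until Section 6, lengths, integrals and $\Delta$ refer to the metric $\sigma_0g$, of total area $\pi N$, unless $g$ is indicated. We let $D_x(r)$ be the closed disc about $x$ of area $\pi r^2$, and we measure distances by this radius. On discs of radius $\PP$ the metric is Euclidean up to a relative error $\PP/N$. We write $\|f\|=\|\nabla f\|_{L^2}$, and $\|\cdot\|_*$ for the dual norm on functions of mean zero.

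Let $\eta_p$ be a smooth radial probability density of fixed profile, supported in $D_p(\ell)$. Put $\tilde f(p)=\int f\eta_p$. This operation is self-adjoint and commutes with $\Delta$, and
\begin{equation}\label{Eeta}
\|\eta_p-\eta_{p'}\|_*^2\le C\log(2+|p-p'|),\qquad \|\eta_p\|_*^2\le C\log N .
\end{equation}
We also use the \emph{fine} mollifier, of radius $1/N$. It satisfies the second bound.

\subsection*{LD solutions and their energy}

\begin{definition}
Let $p=(p_1,\dots,p_N)$ be distinct points of $\Sigma$ spanning $\mathbb R^3$, and let $d_i$ be the $g$-distance from $p_i$. An \emph{LD solution} is a solution of $(\Delta_g+2)\varphi=2\pi\sum\tau_i\delta_{p_i}$. These form an $N$-dimensional space. Put $\hat\varphi_i=\lim_{x\to p_i}(\varphi-\tau_i\log d_i)$.

We call $\varphi$ \emph{vertically matched} if $\tau_i>0$ and $\hat\varphi_i=\tau_i\log(2/\tau_i)$ for all $i$. We call it \emph{nondegenerate} if, in addition, every LD solution $\varphi'$, with weights $\tau_i'$, satisfies
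\[
\|\varphi'\|_{L^2}+\max|\tau_i'|\le N^C\max_i\big|\hat\varphi'_i-\tau'_i(\log(2/\tau_i)-1)\big| .
\]
\end{definition}

The mean value property of $\Delta_g+2$ gives, for either mollifier, constants $c_\eta=1+O(1/N)$ and $\lambda_\eta=O(\log N)$ with the following property. Suppose the mollifiers at the $p_i$ have disjoint supports. Replacing $\delta_{p_i}$ by $c_\eta\eta_{p_i}$ then changes an LD solution only inside these supports, and the resulting \emph{smoothing} satisfies $c_\eta\tilde\varphi(p_i)=\hat\varphi_i+\lambda_\eta\tau_i$.

Given $L_0$ with $|L_0-\sigma_0|\le N^{1/4}$, put $t=e^{-L_0}$ and $\kappa=Nt^2/4$. Define
\begin{gather*}
\Gamma(\sigma,L)=\max_{1/2\le q\le2}\Big\{c_\eta q\sigma-\frac{q^2}2\Big(L+\lambda_\eta+\log\frac2q+\frac12\Big)\Big\},\\
\K^0_p(s,L)=\frac1{4\pi}\int\Big(|\nabla s|^2-\frac{2s^2}{\sigma_0}\Big)+\sum_i\Gamma(\tilde s(p_i),L)+\kappa e^{2L},\\
\X=\{(s,L):\ \avg s=\sigma_0,\ \|s\|\le N^{2/3},\ |L-L_0|\le1\}.
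\end{gather*}
On $\X$ we have $|\tilde s-\sigma_0|\le N^{0.7}$ by \eqref{Eeta}. So the maximizing $q$ is $1+O(N^{-1/4})$, and
\begin{equation}\label{EGamma}
\Gamma_\sigma=c_\eta q,\qquad \Gamma_L=-\frac{q^2}2,\qquad
D^2\Gamma=\big(1+O(N^{-1/4})\big)\frac{(c_\eta\dot\sigma-q\dot L)^2}{\sigma_0}.
\end{equation}
Substituting $\tau=e^{-L}q$ shows that
\begin{equation}\label{Ehom}
\K^0_p(s,L)=e^{2L}\big(\mathcal H_p(e^{-L}s)+\kappa\big)
\end{equation}
for a functional $\mathcal H_p$ of $\varphi=e^{-L}s$ alone.

\begin{lemma}\label{LH}
Suppose the mollifiers have disjoint supports. In the above range, the critical points of $\mathcal H_p$ are the smoothings of vertically matched LD solutions, and the critical value is $-\frac14\sum\tau_i^2$. If $D^2\mathcal H_p\ge N^{-C}$ on $H^1$ at a critical point, then the LD solution is nondegenerate.
\end{lemma}
\begin{proof}
Criticality in $\varphi$ is the smoothed LD equation. Criticality in $q$ reads $c_\eta\tilde\varphi(p_i)=\tau_i(\lambda_\eta+\log(2/\tau_i))$, which is vertical matching. Testing the first equation with $\varphi$ gives the value. The Hessian sends the smoothing of $\varphi'$ to
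\[
\sum_i\frac{\hat\varphi'_i-\tau'_i(\log(2/\tau_i)-1)}{\lambda_\eta+\log(2/\tau_i)-1}\,c_\eta\eta_{p_i},
\]
which gives the last claim.
\end{proof}

\section{Rotationally invariant solutions and cages}

\subsection*{Basic facts and notation}

\begin{definition}
A \emph{cage} of size $k$, with $a\le k\le\PP$, consists of a center $o$ and two concentric rings. The rings carry $n_1=2Bk$ and $n_2=28Bk$ equally spaced points, with arbitrary phases. Their radii are given by $r_1^2=(B+1)k$ and $r_2^2=(16B+1)k$. Put
\[
n=R^2=(30B+1)k,\qquad R_j=(1-j\delta)R .
\]
Write $|x|$ for the distance from $o$. The \emph{core}, \emph{hole} and \emph{collar} of the cage are, respectively,
\[
D_o(2\sqrt k),\qquad Z=\{\sqrt k\le|x|\le R\},\qquad A=\{3\sqrt k\le|x|\le R_4\}.
\]
\end{definition}

Let $\mu$ be the rotationally invariant measure with mass $n_j$ on the circle of radius $r_j$, for $j=1,2$. Let $u$ be the radial function that vanishes outside $D_o(R)$ and solves
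\[
\Delta u=2\cdot1_Z-2\pi\mu .
\]
It is constant on $D_o(\sqrt k)$, strictly increasing on $[\sqrt k,r_1]$, and positive and strictly decreasing on $[r_2,R)$. The radii were chosen so that the two one-sided derivatives of $u$ on each ring are opposite. With $\ee=\|u\|^2/4\pi$ we have
\begin{equation}\label{Ee}
\int u\,d\mu-\frac1\pi\int_Zu=2\ee .
\end{equation}

We write boundary data on $\partial A$ as $\sigma+f$, where $\sigma$ is the mean on the outer circle. We let $\|f\|$ be the Dirichlet norm of the harmonic extension to $A$. Let $f_0$ correspond to the data $-u$, and put $h=\|f-f_0\|$.

We displace the ring points in a conformal coordinate centered at $o$. The point of ring $j$ with index $\zeta$, where $\zeta^{n_j}=1$, is multiplied by $e^{w_j(\zeta)}$. We impose
\begin{equation}\label{Eslice}
\textstyle\sum_\zeta\operatorname{Im}w_1=\sum_\zeta\operatorname{Im}w_2=0,\qquad\sum_\zeta\zeta\operatorname{Re}w_2=0 .
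\end{equation}
Let $|w|_m=\sum_j\sum_{|l|\le n_j/2}(1+|l|)^m|\hat w_j(l)|$, where $\hat w_j$ is the discrete Fourier transform. For small $|w|_1$, the center, the two phases and $w$ are local coordinates for the ring points.

\subsection*{Eliminating the rings}

First consider a cage in the plane. Let $S$ solve $\Delta S=-2$ in $A$ with boundary values $f$. Let $G\sim-\log$ be the Dirichlet Green's function of $A$, replaced by its regular part on the diagonal. If $z_i$ are the displaced ring points, put
\[
W(f,w)=\int_A\Big(\frac{|\nabla S|^2}{4\pi}-\frac S\pi\Big)+\sum_iS(z_i)-\frac12\sum_{i,j}G(z_i,z_j).
\]

\begin{lemma}\label{Lplanar}
If $B$ is large and $\delta$ is small, there are $\epsilon_0,c,C>0$, depending only on them, such that the following holds for large $k$ and $h\le\epsilon_0k$. The function $W(f,\cdot)$ has a unique small critical point $w(f)$ subject to \eqref{Eslice}. It satisfies $|w(f)|_1\le C(h+1)/k$, and the inverse of the Hessian there is bounded by $k^C$. The function $W(f):=W(f,w(f))$ is smooth, and
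\[
c\|\dot f\|^2\le D^2W[\dot f,\dot f]\le C\|\dot f\|^2 .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: uniform bounds.} The map $(f/k,w)\mapsto k^{-1}(z_i\,\partial W/\partial z_i)_i$ is real-analytic from the norms $\|\cdot\|$ and $|\cdot|_1$ to $|\cdot|_0$, with bounds independent of $k$. Every term has a kernel that is analytic near the rings, except the interaction of a ring with itself.

For that term, write the points of the ring as $r(\zeta+\xi(\zeta))$, and put
\[
d(\zeta,\zeta')=\frac{\xi(\zeta)-\xi(\zeta')}{\zeta-\zeta'} .
\]
The Fourier coefficients of $d$ have absolute sum at most $|\xi|_1$. So $(1+d)^{-1}$ depends analytically on $\xi$ in the Wiener algebra of two variables. The claim follows, since
\[
\frac1{n_j}\sum_{\zeta'\ne\zeta}\frac{\zeta}{\zeta-\zeta'}\,\zeta^m\zeta'^{m'}=c_{m'}\zeta^{m+m'}\qquad\text{with }|c_{m'}|\le\frac12 .
\]

At $(f_0,0)$ the map is $O(1/k)$, by the choice of radii. In its linearization, the self-interaction acts on the real and imaginary parts of $w_j$ by Fourier multipliers proportional to $\pm|l|(1-|l|/n_j)$. These dominate the remaining terms on high modes, uniformly in $k$. On any fixed number of modes the linearization converges to that of the continuous rings.

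By the implicit function theorem, it therefore suffices to prove two facts for the continuous rings at $(f_0,0)$, in each Fourier mode. The Hessian $W_{ww}$ must be nondegenerate, and $D^2W$ must be positive. Indeed $D^2W$ tends to $\|\dot f\|^2/2\pi$ on high modes, and $|D^3W|\le C/k$.

\emph{Step 2: an inertia count.} We have $W_{ff}=\|\dot f\|^2/2\pi$. Put $E^D=-W_{ww}$. Minimizing the full Hessian over $\dot f$ replaces $G$ by the Neumann Green's function; call the resulting form $-E^N$. Additivity of inertia under Schur complements gives
\[
\operatorname{In}(W_{ff})+\operatorname{In}(-E^N)=\operatorname{In}(-E^D)+\operatorname{In}(D^2W).
\]
So it suffices to show that $E^D$ and $E^N$ are nondegenerate and have the same signature in each mode.

\emph{Step 3: the modes.} Use the coordinate $\mathsf t=\log|z|$, with the rings at $\mathsf t_1$ and $\mathsf t_2$. The rings cut the collar into three intervals, of lengths $\Lambda_0,\Lambda_1,\Lambda_2$ from the inside out. As $B\to\infty$ and $\delta\to0$,
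\begin{equation}\label{Elim}
\Lambda_0\to\infty,\quad e^{\Lambda_1}\to4,\quad e^{2\Lambda_2}\to\tfrac{15}8,\quad
\tfrac{8r_1^2}{n_1}\to4,\quad\tfrac{8r_2^2}{n_2}\to\tfrac{32}7 .
\end{equation}
Let $\xi_j$ and $\xi_j'$ be the $l$-th Fourier coefficients of $\operatorname{Re}w_j$ and $\operatorname{Im}w_j$.

For $l=0$ we have $\xi'=0$ by \eqref{Eslice}, and
\[
E^N=\sum2r_j^2n_j\xi_j^2,\qquad E^D=E^N-\frac{(\sum n_j\xi_j)^2}{\Lambda_0+\Lambda_1+\Lambda_2}.
\]
Both forms are positive, because $\Lambda_0$ is large.

For $l\ge1$, let $G_l$ be the Green's function of $-\partial_{\mathsf t}^2+l^2$ with the relevant boundary conditions. The form is
\[
\sum_j2r_j^2n_j|\xi_j|^2+\sum_{i,j}n_in_j\,(\xi_i\partial_{\mathsf t}-\mathrm il\xi_i')\overline{(\xi_j\partial_{\mathsf t'}-\mathrm il\xi_j')}\,G_l(\mathsf t_i,\mathsf t_j),
\]
where on the diagonal we average the one-sided values. It is positive in $\xi'$.

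Put $x_j=n_j\xi_j/2$. The potential $\phi$ of the displacement solves $\phi''=l^2\phi$ off the rings and jumps by $2x_j$ at $\mathsf t_j$. Criticality in $\xi'$ says that $\phi(\mathsf t_j\pm)=\pm x_j$. Eliminating $\xi'$ and integrating by parts therefore leaves
\[
\sum_j\frac{8r_j^2}{n_j}|x_j|^2-\int(|\phi'|^2+l^2|\phi|^2)=-\bar x^T\mathsf M_lx,
\]
where
\[
\mathsf M_l=\begin{pmatrix}l(b_0+\coth l\Lambda_1)-8r_1^2/n_1&l/\sinh l\Lambda_1\\ l/\sinh l\Lambda_1&l(\coth l\Lambda_1+b_2)-8r_2^2/n_2\end{pmatrix}.
\]
Here $b_i=\coth l\Lambda_i$ in the Dirichlet case and $b_i=\tanh l\Lambda_i$ in the Neumann case. In the limit \eqref{Elim}, the following hold in both cases.
\begin{itemize}
\item For $l=1$, \eqref{Eslice} forces $x_2=0$. The remaining entry is $-28/15$.
\item For $l=2$, the upper left entry is $4/255$ and the off-diagonal entry is $64/255$. Since $b_2\le289/161$, the lower right entry is less than $2$. So $\det\mathsf M_2<8/255-(64/255)^2<0$.
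\item For $l=3$, we have $b_2\ge2863/3887$. So the diagonal entries exceed $2$ and $0.6$, while the off-diagonal entry is less than $0.1$. Thus $\mathsf M_3>0$.
\end{itemize}
These strict statements persist for $B$ large and $\delta$ small. Finally $\mathsf M_l\ge\mathsf M_3$ for $l\ge3$, because the Dirichlet integral increases with $l$.
\end{proof}

Now return to the sphere. Consider the terms of $\K^0$ that come from the collar and the ring points, and minimize them over $s|_A$ with boundary values $\sigma+f$. Call the result $\mathcal W^0(f,\sigma,L)$. Do the same with displaced ring points and fine mollifiers, and then pass to the critical point in $w$. Call that result $\mathcal W^1(f,\sigma,L)$. Put $\psi=\mathcal W^1-\mathcal W^0$.

\begin{lemma}\label{Lpsi}
The function $\psi$ is well defined and smooth for $h\le\epsilon_0k/2$ and $|\sigma-\sigma_0|,|L-\sigma_0|\le N^{0.7}$. With constants depending only on $B$ and $\delta$,
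\[
|\psi|\le Ch^2+o(k^2),\qquad|D_f\psi|\le Ch+o(k),\qquad-\tfrac1{2\pi}+2c\le D_f^2\psi\le C .
\]
A derivative of bounded order, with $j$ differentiations in $(\sigma,L)$, is at most $\PP N^{-j}$.
\end{lemma}
\begin{proof}
Write $s=\sigma+s_1$. The interior equation is
\[
\Delta s_1=-2(\sigma+s_1)/\sigma_0+2\pi c_\eta\sum q_i\eta_{p_i},\qquad q_i=q(\sigma+\tilde s_1(p_i),L).
\]
With fine mollifiers, the mean value property expresses the minimum through the point Green's function of the collar.

From both $\mathcal W^0$ and $\mathcal W^1$ subtract the quantity $30Bk\,\Gamma(\sigma,L)-|A|\sigma^2/2\pi\sigma_0$. What remains is a smooth function of $(f,w,\sigma/\sigma_0,L/\sigma_0)$, with derivatives bounded by $\PP$. It differs from the corresponding planar expression by a constant of size $O(k)$ and an error $O(N^{-1/5})$, derivatives included. Since $k^C\le\PP$, the critical point of Lemma \ref{Lplanar} persists.

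The planar version of $\mathcal W^0$ is quadratic, with Hessian $\|\dot f\|^2/2\pi$. At $f_0$, both planar functions agree with the expression for continuous undisplaced rings. The error is $o(k^2)$ in value and $o(k)$ in the first derivative. The claims follow from Lemma \ref{Lplanar}.
\end{proof}

Fix a cutoff $\chi$ that equals $1$ near $0$, is supported in $[0,\epsilon)$, and satisfies $|r\chi'|+|r^2\chi''|\le\epsilon$. A slowly varying function of $\log r$ will do. Put $\Psi=\chi(h/k)\psi$, extended by zero. For small $\epsilon$, Lemma \ref{Lpsi} gives
\begin{equation}\label{EPsi}
|\Psi|\le C\epsilon^2k^2,\qquad|D_f\Psi|\le Ck,\qquad D_f^2\Psi\ge-\tfrac1{2\pi}+c,
\end{equation}
with constants depending only on $B$ and $\delta$.

\section{Configurations and the modified energy}

\subsection*{Trees and configurations}

We choose sizes $k_1=a$, $k_2=a^6$, $k_3=a^{12}$, $k_4,\dots,k_d$, and $k_{d+1}=N$, such that
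\begin{equation}\label{Esizes}
k_j^2\le k_{j+1}\le\exp(k_j^{1/3}),\qquad k_d=\lceil\log^3N\rceil,\qquad d\le C\log^*N .
\end{equation}
To do so, start from $N$ and replace $k$ by $\max(a^{24},\lceil\log^3k\rceil)$ as long as $k>e^{a^4}$. The last number obtained is $k_4$.

Put $m_j=\lfloor\theta k_{j+1}/k_j\rfloor$. We consider rooted trees whose root has level $d+1$, and in which a node of level $j+1$ has at most $m_j$ children, all of level $j\ge1$. A node $\alpha$ of level $j$ has size $k_\alpha=k_j$. By \eqref{Esizes}, for every node $\beta$,
\begin{equation}\label{Edesc}
\textstyle\sum k_{\beta'}^2\le Ck_\beta^{3/2},\qquad\text{summed over the proper descendants $\beta'$ of $\beta$.}
\end{equation}

\begin{definition}\label{Dconf}
A \emph{configuration} $y$ for a tree assigns a cage of size $k_\beta$ to each node $\beta$ other than the root. It also assigns $k_\alpha-\sum_\beta n_\beta$ \emph{free points} to each node $\alpha$, where the sum is over the children of $\alpha$.

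Let $\Omega_\alpha$ be the core of $\alpha$, or $\Sigma$ if $\alpha$ is the root. Write $D_\beta(r)$ for discs about the center $o_\beta$. We require the following for each $\alpha$, where $R$ and $R_2$ refer to the size of its children.
\begin{enumerate}
\item[(i)] Distinct children satisfy $|o_\beta-o_{\beta'}|\ge(2-\delta)R$.
\item[(ii)] Each child satisfies $D_\beta(R)\subset\Omega_\alpha$.
\item[(iii)] The free points of $\alpha$ lie in the \emph{allowed set} $\Omega_\alpha\setminus\bigcup_\beta\operatorname{int}D_\beta(R_2)$.
\end{enumerate}
\end{definition}

The configurations for a given tree form a compact set $Y$. Each has exactly $N$ ring points and free points, denoted $p(y)$, and its collars are pairwise disjoint. Put $\nu_y=\sum\eta_{p_i}$.

\begin{lemma}\label{Lfill}
Let $\alpha$ be a node of size $k$ whose children have size $k'$; put $k'=2$ if there are none. Let $D=D_\alpha(\sqrt k)$, or $D=\Sigma$ for the root. The $k$ points belonging to $\Omega_\alpha$ can be arranged in $D$, in accordance with Definition \ref{Dconf}, so that
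\[
\big\|\textstyle\sum\eta_{p_i}-\frac1\pi1_D\big\|_*^2\le Ckk'\log k' .
\]
\end{lemma}
\begin{proof}
Divide $D$ into $k$ cells of area $\pi$ and bounded diameter. Since $\theta$ is small, the children can be placed so that the discs $D_\beta(2R)$ are disjoint and lie in $D$. Fill their cores inductively.

Assign to $\beta$ exactly $n_\beta$ cells inside $D_\beta(2R)$, including all cells that meet $D_\beta(R_2)$. Put one free point in every other cell. This pairs each point with a cell at distance at most $r=C\sqrt{k'}$. The value $\tilde f(p_i)$ differs from the mean of $f$ on the paired cell by at most $C\sqrt{\log k'}\,\|\nabla f\|_{L^2(D_{p_i}(2r))}$. These discs overlap at most $Ck'$ times. Now sum and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection*{Convexity and estimates}

Define
\[
\K_y=\K^0_{p(y)}+\sum_\beta\Psi_\beta,\qquad F(y)=\inf_\X\K_y .
\]
As an infimum of continuous functions, $F$ is upper semicontinuous. We call $y$ \emph{tame} if $\|\nu_y\|_*\le N^{3/5}$. We measure variations by $|(\dot s,\dot L)|^2=\|\dot s\|^2+N\dot L^2$.

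\begin{lemma}\label{Lconvex}
If $y$ is tame, then $D^2\K_y\ge c$ on $\X$, with $c$ independent of $\ell$. The minimizer $x_y=(s,L)$ satisfies $\|s\|\le CN^{3/5}$ and $L=L_0+o(1)$. For every $x\in\X$,
\begin{equation}\label{Econvex}
c|x-x_y|^2\le\K_y(x)-F(y)\le C\|D\K_y(x)\|_*^2 .
\end{equation}
The convexity also holds for $\K^0_p$ with fine mollifiers, under the same bound on $\sum\eta_{p_i}$.
\end{lemma}
\begin{proof}
Let $f$ have mean zero, and let $f_1$ be its projection onto spherical harmonics of degree at most a fixed $l$. By tameness and \eqref{Eeta},
\[
\frac1N\sum\tilde f(p_i)^2\ge\frac1N\sum(2\tilde ff_1-f_1^2)(p_i)=\avg f_1^2-o(1)\|f\|^2 .
\]
Also $\avg f_1^2\ge\avg f^2-Cl^{-2}\|f\|^2$. By \eqref{EGamma}, the terms $D^2\Gamma$ therefore cancel the negative term $-4\avg\dot s^2$ of the Hessian. The error is an arbitrarily small multiple of $\|\dot s\|^2$, plus a bounded multiple of $\dot L^2$.

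The collars are disjoint. So by \eqref{EPsi}, the Dirichlet term and the $D^2_f\Psi_\beta$ together contribute at least $c\|\dot s\|^2$. The derivatives of the $\Psi_\beta$ involving $\sigma$ or $L$ contribute $O(\PP N^{-1/2})$ in total, by Lemma \ref{Lpsi}. The term $\kappa e^{2L}$ contributes at least $e^{-2}N\dot L^2$. This proves convexity.

Next, $\|D_s\K_y(\sigma_0,L)\|_*\le CN^{3/5}$ and $\partial_L\K_y=\frac N2(e^{2(L-L_0)}-1+o(1))$. These two facts locate the minimizer, and \eqref{Econvex} follows from convexity.
\end{proof}

By \eqref{Econvex}, $F$ and $x_y$ are continuous at tame configurations.

\begin{lemma}\label{Lglobal}
For each tree, $L_0$ can be chosen so that $\max_YF=0$ and $|L_0-\sigma_0|\le\PP$. Then $F(y)\ge-1$ implies $\|\nu_y\|_*\le\PP\sqrt N$.
\end{lemma}
\begin{proof}
Put $\Phi=-\frac N2(L_0-\sigma_0)$. Expanding $\Gamma$ gives $\K_y(\sigma_0,L_0)=\Phi+O(\PP N)$ for every $y$. For the configuration of Lemma \ref{Lfill}, \eqref{Econvex} then gives $F\ge\Phi-\PP N$.

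For any $y$ and any $f$ of mean zero with $\|f\|\le N^{2/3}$, we have by \eqref{Eeta} and \eqref{EGamma}
\[
\K_y(\sigma_0+f,L_0)\le\Phi+\PP N+\Gamma_\sigma(\sigma_0,L_0)\,\nu_y(f)+C\|f\|^2\log N .
\]
Optimizing in $f$ gives
\[
F(y)\le\Phi+\PP N-c\min(\|\nu_y\|_*,N^{2/3})^2/\log N .
\]
Hence $\max F=\Phi+O(\PP N)$. This maximum is continuous in $L_0$ and changes sign in the permitted range. Both claims follow.
\end{proof}

We fix such an $L_0$, and call $y\in Y$ \emph{optimal} if $F(y)\ge-1$. Any configuration obtained from an optimal one by moving $\PP$ points is tame.

For tame $y$, the minimizer satisfies
\begin{equation}\label{EEL}
\Delta s=-2+E+2\pi\sum q_i\eta_{p_i}+\dv J,\qquad q_i=1+O(N^{-1/4}),\qquad\tilde E=o(1).
\end{equation}
Here $J=\sum J_\beta$, where $J_\beta$ represents $D_f\Psi_\beta$. It is supported in the collar of $\beta$, and $\|J_\beta\|_{L^2}\le Ck_\beta$. The term $E$ collects $-2(s-\sigma_0)/\sigma_0$, the terms $\partial_\sigma\Psi_\beta$, and the Lagrange multiplier for $\avg s$. Integrating the equation shows that the multiplier is $O(N^{-1/4})$. Away from the collars, $E$ is bounded in $L^2$ on unit discs.

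\begin{lemma}\label{Llocal}
Let $y$ be tame. Let $f$ be supported in a disc of radius $\PP$, vanish on the collars of $y$, and satisfy $\|f\|_{C^1}\le\PP$. Then
\[
\K_y(s+f,L)=F(y)+\frac{\|f\|^2}{4\pi}+o(1),\qquad D\K_y(s+f,L)=-\frac{\Delta f}{2\pi}+o(1).
\]
Here and below, $s+f$ is corrected by the constant $\avg f=O(\PP/N)$ so as to lie in $\X$. This correction changes $\K_y$ by $o(1)$.
\end{lemma}
\begin{proof}
The first variation at $x_y$ vanishes. By tameness, at most $\PP N^{3/5}$ points lie near the support of $f$. So by \eqref{EGamma} and Lemma \ref{Lpsi}, every term of the second variation other than the Dirichlet term contributes $O(N^{-1/5})$. For the last sentence, the derivative of $\K_y$ along constants is $O(N^{3/4})$.
\end{proof}

\section{Matched Linearized Doubling solutions}

\subsection*{Moving one point}

Suppose $y$ is tame, and that moving one free point from $p$ to $p'$ gives a tame $y'$ with $F(y')\le F(y)+1$. We have
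\[
\K_{y'}(x_y)-F(y)=\Gamma(\tilde s(p'),L)-\Gamma(\tilde s(p),L),\qquad D\K_{y'}(x_y)=\eta_{p'}-\eta_p+o(1).
\]
So \eqref{Econvex} and \eqref{Eeta} give
\begin{equation}\label{Eone}
\tilde s(p')\le\tilde s(p)+C\log(2+|p-p'|).
\end{equation}
For an optimal $y$ and a node $\alpha$, let $\sigma_\alpha$ be the minimum of $\tilde s$ over the free points of $\alpha$. Put $v_\alpha=\sigma_\alpha-\tilde s$ and $\omega_\alpha=C\log k_\alpha$. Then
\begin{equation}\label{Ev}
v_\alpha\ge-\omega_\alpha\ \text{ on the allowed set of }\alpha,\qquad v_\alpha\le0\ \text{ at its free points}.
\end{equation}
If the children of $\alpha$ have size $k$, then $\omega_\alpha\le Ck^{1/3}$ by \eqref{Esizes}.

\begin{lemma}\label{Lobs}
Let $y$ be tame, let $D$ be a disc of radius at most $\PP$ that meets no collar, and let $\omega\ge1$. Suppose $v=\mathrm{const}-\tilde s$ satisfies $v\ge-\omega$ on $D$, and $v(p_i)\le0$ for all $p_i\in D$. Let $D'$ be the set of points of $D$ at distance at least $2$ from $\partial D$.
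\begin{enumerate}
\item[(i)] On $D'$ we have $|\Delta v|\le C\omega$, and $v\le C\omega$ within $2\ell$ of each $p_i$. Consequently $\Delta v\ge1$ where $v>C\omega$, and $(v-C\omega)_+$ is subharmonic.
\item[(ii)] If $v(x)>C\omega$, $r^2\ge C\omega$ and $D_x(2r)\subset D'$, then $v\ge r^2/50$ on a disc of radius $r/50$ in $D_x(2r)$.
\item[(iii)] If $v\le C\omega$ on a disc of radius $r\ge2$ in $D'$, then $\|\nabla s\|_{L^2}\le C\omega r$ on the concentric disc of radius $r-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{EEL}, $\Delta v=2+o(1)-2\pi\sum q_i\tilde\eta_{p_i}\le3$. Jensen's formula on $D_{p_i}(1)$ shows that $D_{p_i}(\frac12)$ contains at most $C\omega$ points. This bounds $\Delta v$. Harnack's inequality for $v+\omega$ then gives the rest of (i).

For (ii), apply the maximum principle to $v-|\cdot-x|^2/5$ on $D_x(r)\cap\{v>C\omega\}$. This gives $x'\in\partial D_x(r)$ with $v(x')\ge r^2/5$. Put $\varrho=r/10$. For $z\in D_{x'}(\varrho/2)$,
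\[
v(z)\ge\avg_{D_z(\varrho)}v-\varrho^2\ge\tfrac14\avg_{D_{x'}(\varrho/2)}v-\omega-\varrho^2\ge\tfrac14v(x')-C\omega-\varrho^2\ge r^2/50 .
\]
Part (iii) follows from interior estimates on unit discs, since $\Delta s$ is bounded by $C\omega$ in $L^2$ on each of them.
\end{proof}

\subsection*{Moving one cage}

From now on $y$ is optimal. We call a node $\alpha$ \emph{regular} if it is the root, or if
\[
\int_{D_\alpha(\sqrt{k_\alpha})}|v_\alpha|=o(k_\alpha^2)\qquad\text{and}\qquad v_\alpha\ge ck_\alpha\ \text{ on }\Omega_\alpha\setminus D_\alpha(\tfrac32\sqrt{k_\alpha}).
\]
In the next two lemmas, $\alpha$ is a regular node with at least one child. The quantities $k$, $n$ and $R$ refer to its children, and $\omega=\omega_\alpha$.

\begin{lemma}\label{Lroom}
There is a disc $D_{o'}(4R)\subset\Omega_\alpha$ that meets no $D_\beta(R)$ and on which $|v_\alpha|\le C\omega$.
\end{lemma}
\begin{proof}
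Write $v=v_\alpha$. We first show that at most $Ck$ free points of $\alpha$ lie within distance $3$ of a given $D_\beta(R_2)$.

Solve $\Delta\phi=\dv J$ in $H^1_0(D_\beta(R))$. By \eqref{Edesc}, $\|\phi\|\le Ck$. Since $\phi$ is harmonic for $|x|>R_4$, we have $|\phi|\le Ck$ for $|x|\ge R_3$. Now $\Delta(\tilde s-\tilde\phi)\ge-3$ on $D_\beta(R-1)$, and the boundary of this disc is allowed. The maximum principle gives $\tilde s\le\sigma_\alpha+Ck$ on $R_3\le|x|\le R-1$. At a free point $p$ as above we have $\tilde s(p)\ge\sigma_\alpha$. So Jensen's formula bounds the number of points in $D_p(\delta R/4)$ by $Ck$. Boundedly many such discs cover all these free points.

Let $\Theta$ be the piecewise linear function that is $0$ below $R^2/100$ and $1$ above $R^2/50$. Let $\chi_0\equiv1$ if $\alpha$ is the root. Otherwise let $\chi_0$ be a standard cutoff, equal to $1$ on $D_\alpha(\frac12\sqrt{k_\alpha})$ and supported in $D_\alpha(\sqrt{k_\alpha})$.

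Test the mollified equation \eqref{EEL} with $\chi_0\Theta(v)$. By Lemma \ref{Lobs}(i), the other free points of $\alpha$ contribute nothing. The exceptional free points, together with the points of the children, number at most $C\theta k_\alpha$. The mollification of $\dv J$ is the divergence of a field $\tilde J$ with the same local $L^2$ bounds. Integrating by parts,
\[
\int\chi_0\Theta(v)\le-\int\chi_0\Theta'(v)|\nabla v|^2+\int v_+|\Delta\chi_0|+C\theta k_\alpha+\int|\tilde J|\,\big|\nabla(\chi_0\Theta(v))\big| .
\]
The second term on the right is $o(k_\alpha)$, by regularity. Each child contributes at most $Ck^2$ to $\int|\tilde J|^2$, and $\Theta'\le C/k$. So the last term is at most $\int\chi_0\Theta'(v)|\nabla v|^2+C\theta k_\alpha$. Hence the set $\{\chi_0=1,\ v\ge R^2/50\}$ has area at most $(C\theta+o(1))k_\alpha$.

Since $\theta$ is small, some disc $D_{o'}(7R)\subset\{\chi_0=1\}$ meets no $D_\beta(R)$ and contains no disc of radius $R/50$ on which $v\ge R^2/50$. Now apply Lemma \ref{Lobs}(ii) with $r=R$.
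\end{proof}

\begin{lemma}\label{Lmove}
For each child $\beta$ of $\alpha$ the following hold, with $u$ centered at $o_\beta$.
\begin{enumerate}
\item[(i)] The boundary data of $s$ on the collar of $\beta$ satisfy $h=o(k)$.
\item[(ii)] $\int_{D_\beta(R)}|\tilde s+u-\sigma'|=o(k^2)$ for some constant $\sigma'$.
\item[(iii)] $v_\alpha(o_\beta)\le o(k_\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We build a second copy of $\beta$ at the point $o'$ of Lemma \ref{Lroom}. Then we dissolve the original into free points.

\emph{Step 1: insertion.} By Lemma \ref{Lobs}(iii), $\|\nabla s\|_{L^2}\le C\omega R=o(k)$ on $D_{o'}(3R)$. So by \eqref{EEL}, on this disc $\nu_y=1/\pi+o(k)$ in the norm dual to $(\int|\nabla f|^2+R^{-2}f^2)^{1/2}$.

Remove the $n$ free points nearest to $o'$. Testing with smooth cutoffs shows that they lie in $D_{o'}((1+o(1))R)$ and include all points of $D_{o'}((1-o(1))R)$. The dual norm is monotone on positive measures. Hence the sum of their mollifiers is $\frac1\pi1_{D_{o'}(R)}+o(k)$.

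Insert at $o'$ a cage with the same subtree as $\beta$, and fill its core by Lemma \ref{Lfill}. Call the result $y^+$, and let $u'$ be the function $u$ of the new cage. We evaluate $\K_{y^+}$ at $x=(s-\tilde u',L)$.

At $x$ the new cage has $h=o(k)$. So by Lemma \ref{Lpsi}, \eqref{EPsi} and \eqref{Edesc}, the new terms $\Psi$ have total value $o(k^2)$ and total derivative $o(k)$. Lemma \ref{Llocal} then gives
\[
D\K_{y^+}(x)=\tfrac1\pi\tilde1_Z-\tilde\mu+\sum_{\rm new}\eta_{p_i}-\sum_{\rm removed}\eta_{p_i}+o(k)=o(k).
\]
With \eqref{Ee} and $|v_\alpha|\le C\omega$ it also gives
\[
\K_{y^+}(x)=F(y)+\ee-\sum_{\rm new}u'(p_i)+\sum_{\rm removed}u'(p_i)+o(k^2)=F(y)-\ee+o(k^2).
\]
By \eqref{Econvex}, the minimizer $(s^+,L^+)$ for $y^+$ satisfies
\begin{equation}\label{Eins}
F(y^+)=F(y)-\ee+o(k^2),\qquad\|s^+-s+\tilde u'\|=o(k).
\end{equation}

\emph{Step 2: dissolution.} Fix a point $p''$ with $|p''-o'|=2R$. In $y^+$, delete $\beta$ and everything in its core. Replace these $n$ \emph{old} points by $n$ \emph{new} free points of $\alpha$. Place the new points in $D_\beta(R)\cup\{p''\}$ so as to maximize $F$. The result $\bar y$ lies in $Y$, so
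\begin{equation}\label{Ebar}
F(\bar y)\le F(y)+1 .
\end{equation}
Let $(\bar s,\bar L)$ be its minimizer. Let $\bar\sigma$ be the minimum of $\tilde{\bar s}$ over the new points, and put $\bar v=\bar\sigma-\tilde{\bar s}$. By \eqref{Eone}, $\bar v\ge-\omega$ on $D_\beta(R)\cup\{p''\}$.

Only new points lie in the interior of $D_\beta(R_2)$, so Lemma \ref{Lobs} applies there. Put $I=\frac1\pi\int_Z\bar v_+$. Subharmonicity gives
\[
V:=\sup_{D_\beta(R_3)}|\bar v|\le C(\omega+I/k).
\]
Also $|\nabla\bar v|\le C(V+\omega)$ on the rings of $\beta$.

We now estimate $\K_{y^+}(\bar s-\tilde u,\bar L)-F(\bar y)$ term by term.
\begin{itemize}
\item By the equation for $u$, the integral in $\K^0$ changes by
\[
\ee-\frac1\pi\int_Z\bar v+\int\bar v\,d\mu+\frac1\pi\int u+o(k^2).
\]
\item The free points common to $y^+$ and $\bar y$ contribute at most $0$. Indeed $u\ge0$ near them, and $\Gamma$ increases in $\sigma$.
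\item Each new point contributes at least $\Gamma(\bar\sigma,\bar L)$ to $F(\bar y)$. We compare each old point with this value.
\item The old ring points are $O(k^{-1/2})$ apart. They contribute $-\int(\bar v+u)\,d\mu+o(k)V+o(k^2)$.
\item On the core we have $u\ge u(o_\beta)$ and $\bar v\ge-\omega$. So the $k$ old points there contribute at most $-k\,u(o_\beta)+o(k^2)$.
\item The terms $\Psi$ of the proper descendants of $\beta$ total $o(k^2)$.
\end{itemize}
Adding these and using \eqref{Ee}, we get
\[
\K_{y^+}(\bar s-\tilde u,\bar L)\le F(\bar y)-\ee-\tfrac12I+\Psi_\beta(\bar s-\tilde u,\bar L)+o(k^2).
\]
Combining this with \eqref{Econvex}, \eqref{Eins} and \eqref{Ebar} yields
\begin{equation}\label{Ekey}
c\|s^+-\bar s+\tilde u\|^2+\tfrac12I\le\Psi_\beta(\bar s-\tilde u,\bar L)+o(k^2).
\end{equation}

\emph{Step 3: conclusion.} By \eqref{EPsi} and \eqref{Ekey}, $I\le C\epsilon^2k^2$. Suppose $\bar v>C\omega$ somewhere in $D_\beta(R_3)$. By subharmonicity, this then happens on the boundary circle. Lemma \ref{Lobs}(ii) with $r=\delta R/3$ gives $I\ge ck^2$. These two constants depend only on $B$ and $\delta$, so we have a contradiction for small $\epsilon$.

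Thus $|\bar v|\le C\omega$ on $D_\beta(R_3)$, and $\|\nabla\bar s\|_{L^2(D_\beta(R_4))}=o(k)$ by Lemma \ref{Lobs}(iii). By Lemma \ref{Lpsi}, the right side of \eqref{Ekey} is $o(k^2)$. With \eqref{Eins} we obtain
\[
I=o(k^2),\qquad\|s-\tilde u'-\bar s+\tilde u\|=o(k).
\]
Since $\tilde u'$ vanishes on $D_\beta(R)$, this proves (i). With the Poincar\'e inequality it also proves (ii).

Finally, $\tilde{\bar s}(o_\beta)\ge\tilde{\bar s}(p'')-C\omega$, and $\|s-\bar s\|\le Ck$, and $|v_\alpha(p'')|\le C\omega$. By \eqref{Eeta}, $v_\alpha(o_\beta)\le Ck\sqrt{\log k_\alpha}$. This proves (iii).
\end{proof}

\begin{prop}\label{Pint}
For every optimal $y$ the following hold. All the constraints in Definition \ref{Dconf} are strictly satisfied. Every cutoff $\chi(h/k)$ equals $1$ near $x_y$. Each free point is at distance at least $3\ell$ from all other points.
\end{prop}
\begin{proof}
We argue downward from the root. Let $\alpha$ be regular and let $\beta$ be a child, with $u$ and $\sigma'$ as in Lemma \ref{Lmove}. The cutoff of $\beta$ equals $1$, by Lemma \ref{Lmove}(i).

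\emph{The cages.} If $\alpha$ is not the root, Lemma \ref{Lmove}(iii) and regularity place $o_\beta$ in $D_\alpha(\frac32\sqrt{k_\alpha})$. Next suppose a sibling $\beta'$ has $|o_\beta-o_{\beta'}|\le(2-\delta/2)R$. By Lemma \ref{Lmove}(ii), $u_\beta-u_{\beta'}$ is then within $o(k)$ of a constant, in mean, on $D_\beta(R)\cap D_{\beta'}(R)$. This is false for the explicit functions $u$.

\emph{The free points near $\beta$.} There are no collars in $R_4<|x|<R$, so $\Delta\tilde s\ge-3$ there. Apply the sub-mean value inequality on discs whose radius is a small multiple of $R$. With Lemma \ref{Lmove}(ii) this gives
\[
\tilde s\le\sigma'-u+o(k)\le\sigma'-ck\qquad\text{on }R_2\le|x|\le R_1 .
\]
The same lemma provides allowed points near $\partial D_\beta(R)$ at which $\tilde s\ge\sigma'-o(k)$. By \eqref{Ev}, no free point of $\alpha$ lies in $D_\beta(R_1)$.

\emph{The core of $\beta$.} Solve $\Delta\phi=\dv J$ in $H_0^1(D_\beta(\frac52\sqrt k))$. By \eqref{Edesc}, $|\tilde\phi|\le Ck^{3/4}\sqrt{\log k}=o(k)$. The sub-mean value inequality for $\tilde s-\tilde\phi$ gives $\tilde s\le\sigma'-u+o(k)$ on the core.

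At least half of $D_\beta(\sqrt k)$ is allowed for $\beta$. So Lemma \ref{Lmove}(ii) and \eqref{Ev} give $\sigma_\beta=\sigma'-u(o_\beta)+o(k)$. Therefore $\beta$ is regular, and its free points lie in $D_\beta(\frac32\sqrt k)$. The child uses the regularity of its parent only through Lemma \ref{Lroom}, so the errors do not accumulate along the tree.

\emph{Separation.} Let $p$ be a free point. By the above, $D_p(3)$ is allowed and meets no collar. Let $\eta^1_p$ be the mollifier of radius $1$. Let $\Upsilon_p$ be the solution of $\Delta\Upsilon_p=2\pi(\eta_p-\eta_p^1)$ supported in $D_p(1)$.

Move $p$ to a point $p'$ at distance $1$, and call the result $y'$. Put $x=(s-\Upsilon_p+\Upsilon_{p'},L)$. By Lemma \ref{Llocal},
\[
D\K_{y'}(x)=\eta_{p'}^1-\eta_p^1+o(1),\qquad
\K_{y'}(x)-F(y)=(\tilde s-\tilde\Upsilon_p)(p')-(\tilde s-\tilde\Upsilon_p)(p)+O(1).
\]
In the second formula, the term $\tilde s(p')-\tilde s(p)$ carries a harmless factor $1+o(1)$. By \eqref{Econvex} and optimality,
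\[
(\tilde s-\tilde\Upsilon_p)(p')-(\tilde s-\tilde\Upsilon_p)(p)\le C,
\]
with $C$ independent of $\ell$. If another point lay within $3\ell$ of $p$, Jensen's formula would make the average of the left side over $p'$ at least $\frac12\log(1/5\ell)-1$. This is impossible for small $\ell$.
\end{proof}

\subsection*{The family of matched solutions}

Write $p(y,w)$ for the $N$ points of $y$, with the rings displaced by $w=(w_\beta)$.

\begin{prop}\label{Pfamily}
For each tree there are an open set $\mathcal U\subset\Sigma^N$ and a smooth family $\varphi_p$, $p\in\mathcal U$, of vertically matched, nondegenerate LD solutions with the following properties.
\begin{enumerate}
\item[(i)] Each $p\in\mathcal U$ is within $t^{1/20}$ of some $p(y,w)$ with $y$ optimal and all $|w_\beta|_1=o(1)$. In particular $d_g(p_i,p_j)\ge1/N$ for $i\ne j$, and $\sum p_i\otimes p_i\ge\mathrm{Id}$.
\item[(ii)] $\tau_i=e^{-L}(1+O(N^{-1/4}))$ for some $L$ with $|L-L_0|<1$. Also $\|\varphi_p\|_{L^2}\le N^Ct$, and $\varphi_p\ge t$ wherever $d_i\ge\sqrt{\tau_i}$ for all $i$.
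\item[(iii)] If $\|\mathcal R\|_{C^2(\mathcal U)}\le t^{9/4}$, then $\mathcal E+\mathcal R$ has a critical point in $\mathcal U$, where $\mathcal E(p)=\sum\tau_i^2$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $y$ belong to the compact set $Y'=\{F\ge-t^{1/10}\}$. Near $x_y$ the cutoffs equal $1$. So, as in \eqref{Ehom}, $e^{-2L}\K_y-\kappa$ is a function of $\varphi=e^{-L}s$ alone. At $x_y$ its gradient is $O(t^2|F(y)|)$ and its Hessian is at least $ct^2$. Its third derivatives are $O(N^Ct^2)$. Hence it has a nondegenerate critical point within $N^Ct^{1/10}$ of $x_y$, with value
\[
-\kappa+e^{-2L}F(y)+O(N^Ct^{11/5}).
\]

Consider also the function $\mathcal H_{p(y,w)}(\varphi)$ of $(\varphi,w)$, with fine mollifiers at the ring points. Eliminate $w$ and the values of $\varphi$ inside the collars. Since $\mathcal W^0+\psi=\mathcal W^1$, we get the same result as when we eliminate the values inside the collars from $e^{-2L}\K_y-\kappa$.

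Therefore $\mathcal H_{p(y,w)}(\varphi)$ has a critical point $(\varphi,w(y))$ with the above value. It depends continuously on $y$, and $|w_\beta(y)|_1=o(1)$. By Lemmas \ref{Lplanar} and \ref{Lconvex} and block elimination, its Hessian in $(\varphi/t,w)$ has inverse bounded by $N^Ct^{-2}$. By Proposition \ref{Pint} the mollifiers have disjoint supports. So Lemma \ref{LH} gives a vertically matched LD solution, with
\begin{equation}\label{EE}
\mathcal E\big(p(y,w(y))\big)=4\kappa-4e^{-2L}F(y)+O(N^Ct^{11/5}).
\end{equation}

Now smooth this LD solution with fine mollifiers at all points. Displacing the rings and changing the mollifiers alters $\|s\|$ and $\|\sum\eta_{p_i}\|_*$ by at most $\PP\sqrt N$. So the last statement of Lemma \ref{Lconvex} applies, and $D^2\mathcal H_p\ge N^{-C}$. The solution is therefore nondegenerate. It extends by the implicit function theorem to the $t^{1/20}$-neighborhood $\mathcal U$ of $\{p(y,w(y)):y\in Y'\}$.

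The extension is single-valued. Indeed, a critical point with value $-\kappa'$, where $\kappa'=(1+o(1))\kappa$, is the unique minimizer of the convex functional $\K_p^0$ formed with $\kappa'$. The minimum value is $0$, and this determines $\kappa'$.

Part (i) and the first two claims of (ii) are now clear. At distance at least $2/N$ from all the points, the mean value property and \eqref{Eeta} give $e^L\varphi_p=(1+o(1))\sigma_0$. On the circle $d_i=\sqrt{\tau_i}$, matching gives $\varphi_p\ge cNt$. The maximum principle on the annuli in between completes (ii).

For (iii), note that $w\mapsto\mathcal E(p(y,w))$ is critical at $w(y)$. Its inverse Hessian is a multiple of a block of the inverse above, so it is bounded by $N^Ct^{-2}$. Hence $\mathcal E+\mathcal R$ has a unique critical point $w'(y)$ near $w(y)$. Its critical value $\mathcal E'(y)$ is continuous on $Y'$ and also satisfies \eqref{EE}.

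Since $\max F=0$, the minimum of $\mathcal E'$ on $Y'$ is attained at a point where $F>-t^{1/10}$. By Proposition \ref{Pint} and the continuity of $F$, this point is interior to $Y'$ in the manifold of all centers, phases and free points. So it is a critical point of $\mathcal E'$. As $(y,w)$ are local coordinates for $p$, this proves (iii).
\end{proof}

\section{Main results}

In this section we use the metric $g$.

\subsection*{Initial surfaces from LD solutions}

\begin{prop}\label{Pglue}
For the family of Proposition \ref{Pfamily} there are closed embedded surfaces $\widehat M_p$, $p\in\mathcal U$, with the following properties. Each has genus $N-1$, is symmetric under the reflection in $\Sigma$, and has a catenoidal bridge of size $\tau_i$ at each $p_i$. Moreover
\[
\operatorname{Area}(\widehat M_p)=8\pi-\pi\mathcal E(p)+O(N^Ct^{5/2})\qquad\text{in }C^2(\mathcal U),
\]
and $\widehat M_p$ is minimal whenever $p$ is a critical point of this area.
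\end{prop}
\begin{proof}
\emph{Step 1: initial surfaces.} Use Fermi coordinates about $\Sigma$, in which the metric is $\cos^2z\,g+dz^2$. Define a function equal to $\tau_i\operatorname{arccosh}(d_i/\tau_i)$ for $\tau_i\le d_i\le\sqrt{\tau_i}$, and equal to $\varphi_p$ where $d_i\ge2\sqrt{\tau_i}$ for all $i$. Interpolate with a cutoff in between. The graphs of this function and of its negative form a smooth embedded surface $M_p$ of genus $N-1$.

Parametrize the bridges by $d_i=\tau_i\cosh\sss$ and the polar angle $\vartheta$. Let $\rho$ equal $d_i$ for $d_i\le1/4N$, and be comparable to $1/N$ elsewhere. Let $\|\cdot\|_j$ be the supremum of the local $C^{j,1/2}$ norms in the induced metric multiplied by $\rho^{-2}$. This conformal metric has area at most $N^C$. All functions on $M_p$ are taken to be even under the reflection.

Near a given $p$, we identify the surfaces as follows. Where $\rho\le1/8N$ we keep $(\sss,\vartheta)$ fixed, carrying the polar coordinates along by rotations. Where $\rho\ge1/4N$ we keep the projection to $\Sigma$ fixed. We interpolate in between.

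By nondegeneracy, the first two $p$-derivatives of $\log\tau_i$ and of $\varphi_p/t$ are bounded by $N^C$ in these coordinates, in the scale-invariant norms. The same is then true of the coefficients of the mean curvature operator. In this proof, $O'(X)$ denotes a quantity bounded by $N^CX$ together with its first two $p$-derivatives.

Vertical matching holds for every $p$. So near $p_i$,
\[
\varphi_p=\tau_i\log(2d_i/\tau_i)+O'(td_i),\qquad
\tau_i\operatorname{arccosh}(d_i/\tau_i)=\tau_i\log(2d_i/\tau_i)+O'(t^3/d_i^2).
\]
Let $H$ be the mean curvature. On the bridges, the ambient curvature gives $H=O'(t)$. On the outer graph, the cubic terms give $\rho^2H=O'(t^3/\rho^2)$. On the transition annuli, the two expansions give $\rho^2H=O'(t^{3/2})$. Hence $\rho^2H=O'(t^{3/2})$ in $\|\cdot\|_0$.

We next compute the area of the upper half of $M_p$ minus the area of $\Sigma$, using $r=\sqrt{\tau_i}$. The $i$-th bridge contributes
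\[
\pi\tau_i^2\big(\log(2r/\tau_i)-\tfrac12\big)+O'(t^3).
\]
The rest contributes
\[
\frac12\int(|\nabla\varphi_p|^2-2\varphi_p^2)+O'(t^{5/2})=-\pi\sum\tau_i^2\log(2r/\tau_i)+O'(t^{5/2}),
\]
by Green's formula. So $\operatorname{Area}(M_p)=8\pi-\pi\mathcal E+O'(t^{5/2})$.

\emph{Step 2: the linearized equation.} Let $\mathcal L$ be the Jacobi operator of $M_p$. On bridge $i$, let $\mathsf w_i=b(\sss)(\cos\vartheta,\sin\vartheta)$, where $b\ge0$ is a fixed even bump function. We claim that
\begin{equation}\label{Elin}
\rho^2\mathcal L\phi=E+\sum\mathsf c_i\cdot\mathsf w_i,\qquad\int\phi\,\mathsf w_i\,d\sss\,d\vartheta=0
\end{equation}
has a unique solution $(\phi,\mathsf c)$, and that $\|\phi\|_2+|\mathsf c|\le N^C\|E\|_0$.

Up to errors $O(t^{1/5})$, the operator $\rho^2\mathcal L$ equals $\mathcal L_0=\partial_\sss^2+\partial_\vartheta^2+2\sech^2\sss$ where $\rho\le4t^{1/2}$. Up to the same errors, it equals $\rho^2(\Delta_g+2)$ where $\rho\ge t^{3/4}$.

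Suppose $\|E\|_0=1$. Cut $E$ off between $\rho=t^{1/2}$ and $\rho=2t^{1/2}$. On each cylinder solve \eqref{Elin} for the inner part, with $\mathcal L_0$ in place of $\rho^2\mathcal L$, as follows.
\begin{itemize}
\item On modes $|l|\ge2$, the operator $\mathcal L_0$ is invertible.
\item On modes $\pm1$, its $L^2$ kernel is spanned by $\sech\sss\,e^{\pm\mathrm i\vartheta}$. We choose $\mathsf c_i$ to make the right side orthogonal to the kernel. We then add a kernel element to meet the side condition.
\item On mode $0$, we solve the ordinary differential equation with zero data at $\sss=0$.
\end{itemize}
The relevant part of the cylinder has length at most $N$, so these solutions are bounded there by $N^C$. Cut them off between $\rho=2t^{1/2}$ and $\rho=4t^{1/2}$. Up to an error $O(N^Ct^{1/5})$, we are left with a right side $E'$ supported in $\rho\ge t^{1/2}$, with $\|E'\|_0\le N^C$.

Next solve
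\[
(\Delta_g+2)\varphi'=\rho^{-2}E'+2\pi\sum\tau_i'\delta_{p_i},\qquad\hat\varphi_i'=\tau_i'(\log(2/\tau_i)-1).
\]
To do so, first use $\sum p_i\otimes p_i\ge\mathrm{Id}$ to choose weights that make the right side orthogonal to the kernel. Then correct by an LD solution, using nondegeneracy. Since $\|\rho^{-2}E'\|_{L^1}\le N^C$, the weights are bounded by $N^C$, and so is $\varphi'$ where $\rho\ge t$.

Near $\rho=t^{3/4}$ we have
\[
\varphi'=\tau_i'(\sss\tanh\sss-1)+O(N^Ct^{1/4}).
\]
The function $\sss\tanh\sss-1$ is even, lies in the kernel of $\mathcal L_0$, and satisfies the side condition. We join $\varphi'$ to this multiple of it by a cutoff.

This solves \eqref{Elin} up to an error $N^Ct^{1/5}$, and a Neumann series removes the error. By adding combinations of the components of the $\mathsf w_i$, we can also prescribe arbitrary values in the side conditions. The problem has Fredholm index zero, so the solution is unique.

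\emph{Step 3: the nonlinear equation.} Let $H_\phi$ be the mean curvature of the normal graph of $\phi$. We have $\rho\ge ct$, and the second fundamental form is bounded by $C/\rho$. So for $\|\phi\|_2\le ct$,
\[
\|\rho^2(H_\phi-H-\mathcal L\phi)\|_0\le C\|\phi\|_2^2/t,
\]
together with the corresponding Lipschitz bound. The contraction principle gives $(\phi,\mathsf c)$ of size $N^Ct^{3/2}$ that satisfies the side conditions and
\[
\rho^2H_\phi=\sum\mathsf c_i\cdot\mathsf w_i .
\]
By the implicit function theorem the solution is smooth in $p$. Differentiating the equation twice in $p$ and applying Step 2 gives $\phi=O'(t^{3/2})$ in $\|\cdot\|_2$.

Let $\widehat M_p$ be the normal graph of $\phi$. It is embedded, because $\|\phi\|_2=o(t)$ and the sheets are at least $t$ apart away from the bridges. Its area exceeds that of $M_p$ by $O'(t^3)$. Indeed, the first variation is bounded by $N^C\|\rho^2H\|_0\|\phi\|_2$, and the remainder by $N^C\|\phi\|_2^2$.

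\emph{Step 4: the obstructions.} Move $p_j$ with unit velocity $\mathsf v$. On the support of $\mathsf w_i$, the normal velocity of $\widehat M_p$ is
\[
\pm\delta_{ij}\sech\sss\;\mathsf v\cdot(\cos\vartheta,\sin\vartheta)+O(N^Ct^{1/2}).
\]
By the first variation formula, the gradient of the area is therefore a fixed nonzero multiple of $(\mathrm{Id}+O(N^Ct^{1/2}))\mathsf c$. At a critical point $\mathsf c=0$, so $H_\phi=0$.
\end{proof}

\subsection*{The main theorem}

\begin{proof}[Proof of Theorem A]
\emph{Existence.} For each tree, Propositions \ref{Pfamily}(iii) and \ref{Pglue} give an embedded minimal surface of genus $N-1=\gamma$. Lemma \ref{Lglobal} and Proposition \ref{Pfamily}(i),(ii) give properties (i)--(iii).

\emph{The surface determines the tree.} The set where the second fundamental form has norm at least $1$ lies within $t^{1/3}$ of the points $p_i$, and it contains every waist. So a congruence between two of our surfaces matches their points $p_i$ up to $O(t^{1/3})$.

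In the scaled metric, join two points if their distance is less than $2\ell$. Consecutive points of a ring are $O(k^{-1/2})$ apart. So by Proposition \ref{Pint}, the components with more than one point are exactly the rings. The number of points on a ring determines its level, and whether it is an inner or an outer ring. The mutual distances determine which rings enclose which. Hence nonisomorphic trees give noncongruent surfaces.

\emph{Counting.} Let $T_j$ be the number of isomorphism classes of subtrees with top node at level $j$. Then $T_2=m_1+1\ge\theta a^5$. Since $m_2\ge T_2$, we have $T_3\ge2^{T_2}$. Thus $\log T_3\ge k_3^{2/5}$.

Suppose $j\ge3$ and $\log T_j\ge k_j^{2/5}$. By \eqref{Esizes}, $\log m_j\le k_j^{1/3}\le\frac12\log T_j$. We count only the nodes of level $j+1$ that have exactly $m_j$ children, with pairwise nonisomorphic subtrees. Their number is $\binom{T_j}{m_j}$, and
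\[
\log\binom{T_j}{m_j}\ge m_j\log\frac{T_j}{m_j}\ge\frac\theta4\,\frac{k_{j+1}}{k_j}\log T_j\ge k_{j+1}^{2/5}.
\]
So the induction continues up to the root. Keep only the trees whose root has exactly $m_d$ children, with pairwise nonisomorphic subtrees. The logarithm of their number is at least
\[
(\theta/4)^{d-2}\,N/k_3\ge\gamma\,C^{-\log^*\gamma},
\]
where $C$ now depends on all the fixed constants.

\emph{Symmetries.} For such a tree, an isometry preserving the surface preserves each cage of level $d$. So it moves the center of each such cage by $O(\PP N^{-1/2})$. The discs $D_\beta(R/2)$ of these cages are disjoint and cover a fixed fraction of $\Sigma$. Hence three of the centers have determinant bounded away from zero, uniformly in $N$.

The isometry is therefore close either to the identity or to the reflection in $\Sigma$. Those close to the identity form a subgroup of $O(4)$ contained in a small neighborhood of the identity. Such a subgroup is trivial. This proves (iv).
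\end{proof}

\end{document}
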